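# Sums of $k$ $k$-th powers over a function field

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge 3$ we prove that a positive proportion of the elements of $\mathbb F_q[t]$ are sums of $k$ $k$-th powers of minimal degree, once the characteristic is large in terms of $k$. The same holds for any exponents whose reciprocals add up to $1$, apart from two squares. No unproved hypothesis is used. The result comes from an asymptotic formula, with a power saving, for diagonal equations lying exactly at the square-root barrier of the circle method.

## 1. Introduction

Sums of two squares have density zero, but for $k\ge3$ the sums of $k$ positive $k$-th powers are expected to have positive density in $\mathbb N$; see [Ho1, DHL]. For cubes, Wang [Wa] deduced this from several conjectures, chiefly on Hasse–Weil $L$-functions. Browning, Glas and Wang [BGW] proved the analogue for cubes in $\mathcal O=\mathbb F_q[t]$ assuming only the Ratios Conjecture. Both works use the $\delta$-method, in which the Riemann hypothesis brings the case $k=3$ to within an $\varepsilon$ of the required estimate. For $k\ge4$ it falls short by a power.

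We treat all degrees at once, unconditionally. Write $p$ for the characteristic of $\mathbb F_q$.

**Theorem 1.1.** *Let $s\ge3$, and let $k_1,\dots,k_s\ge2$ be integers with $\sum 1/k_i=1$. Suppose that $p$ is large in terms of the $k_i$.*

1. *The polynomials $f=x_1^{k_1}+\dots+x_s^{k_s}$, with $x_i$ monic of degree $(\deg f)/k_i$, have positive lower density in $\mathcal O$.*
2. *If $D$ is a large common multiple of the $k_i$, then a proportion $1-O(q^{-1/4})$ of the polynomials of degree at most $D$ have the form $\sum x_i^{k_i}$ with $\deg x_i\le D/k_i$.*

In particular, for every $k\geq 3$ the strict sums of $k$ $k$-th powers have positive lower density. The case $k=3$ is the conclusion of [BGW, Theorem 1.1]. Our lower bound for $p$ is not explicit, and we do not reach the small characteristics allowed in that conditional theorem.

Theorem 1.1 follows from a mean square estimate, which we place in a wider setting. Let
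$$F(\mathbf x)=a_1x_1^{k_1}+\dots+a_nx_n^{k_n},\qquad a_i\in\mathbb F_q^\times,\quad k_i\ge2,\quad \sum_{i=1}^n\frac1{k_i}=2 .$$
Let $L=\operatorname{lcm}(k_i)$, let $D$ be a multiple of $L$, and put $d_i=D/k_i$. For $\deg f\le D$ define
$$N(f)=\#\{\mathbf x\in\mathcal O^n: F(\mathbf x)=f,\ \deg x_i\le d_i\}.$$
Let $\mathfrak S(f)$ be the product of the local densities over all places of $\mathbb F_q(t)$. At infinity we use the variables $t^{-d_i}x_i$ and the target $t^{-D}f$.

Let $\Upsilon$ be the set of linear spaces obtained by splitting $\{1,\dots,n\}$ into pairs $\{i,j\}$ with $k_i=k_j$, and imposing on each pair an equation $x_j=\zeta x_i$ with $a_i+a_j\zeta^{k_i}=0$. Let $\omega$ be the number of these spaces that are defined over $\mathbb F_q$.

**Theorem 1.2.** *Assume one of the following.*

- **(U)** *The exponents $k_i$ are not all equal, and $f$ is arbitrary.*
- **(E)** *$F=x_1^k+\dots+x_k^k-x_{k+1}^k-\dots-x_{2k}^k$ with $k\ge3$, and $f=0$.*

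*There is a $\delta>0$ such that, for all large $p$ and $D$,*
$$N(f)=\mathfrak S(f)\,q^{D+n-1}+\mathbf 1_{f=0}\,\omega\, q^{D+n/2}+O\big(q^{(1-\delta)D}\big),\qquad \mathfrak S(f)=1+O(q^{-1/4}).$$
*All constants depend only on the exponents.*

Square-root cancellation in each Weyl sum would bound the minor arcs by about $q^D$, which is the size of the main term. The contribution of $\Upsilon$ shows that this bound is attained. For like powers over $\mathcal O$, Sawin [Sa] obtained the asymptotic formula with a number of variables linear in $k$, following an idea of Pugin. Hase-Liu [HL] then reached $n>2k$. At $n=2k$, Glas and Hochfilzer [GH] proved $N(0)\ll q^{(1+\varepsilon)D}$ for cubes. See Wooley [Wo] for unlike powers at the barrier over $\mathbb Z$, and [BMW] for a singular cubic fourfold.

The proof uses no $L$-functions. It has four ingredients.

1. We regard the circle integral as a single exponential sum in $(\mathbf x,\alpha)$, and replace it by a sum over the critical locus of the phase, in a way that preserves many partial sums. This develops the Hooley–Katz estimate for singular complete intersections [Ho2], and it is related to dimensional reduction for vanishing cycles [Da].
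2. We bound the dimension of the critical locus by tangent space calculations, in the spirit of [Sa, HL].
3. We show that essentially different critical points of a nearly generic $\alpha$ have linearly independent powers. The proof builds a Lie algebra of formal vector fields, much as for Godbillon–Vey sequences, and applies an argument of Goursat–Kolchin–Ribet type [Ka, §1.8].
4. For equal exponents the critical locus has further large components. We remove them by Poisson summation, as in [HB, BGW], but with a modulus of degree close to $D$. The linear spaces are then evaluated by comparison with a random problem.

## 2. Background

### Notation

Let $\kappa=\overline{\mathbb F}_q$, and let $\psi$ be a non-trivial additive character of $\mathbb F_q$. Let $V_e$ be the affine space of polynomials of degree at most $e$. We identify it with the space of binary forms of degree $e$, and common factors are understood in that sense. Put $\mathcal V=\prod V_{d_i}$.

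For a rational function $\varphi$, let $\operatorname{Res}\varphi$ be the coefficient of $t^{-1}$ in its expansion at infinity. Then $\varphi$ defines the functional $v\mapsto\operatorname{Res}(\varphi v)$. We call $\varphi$ *proper* if it vanishes at infinity, and we often use the following fact.

**(2.1)** *A proper rational function whose denominator has degree at most $D$ is zero if it defines the zero functional on $V_D$.*

Put $\theta=1/(4L(n+2))$, $h=\lfloor\theta D\rfloor$ and $\rho=D+n/2$. The letter $\delta$ denotes a positive constant that may decrease finitely many times.

### Major arcs

For $\alpha\in V_D^*$, let $\deg\alpha$ be the least $e$ such that $\alpha(vV_{D-e})=0$ for some non-zero $v\in V_e$. The major arcs $\mathfrak M=\{\deg\alpha\le h\}$ form a closed cone of dimension at most $2h$. With $S(\alpha)=\sum_{\mathbf x\in\mathcal V(\mathbb F_q)}\psi(\alpha(F(\mathbf x)))$, we have
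$$N(f)=q^{-D-1}\sum_\alpha S(\alpha)\psi(-\alpha(f)).$$
Let $I(f)$ be the contribution from $\alpha\notin\mathfrak M$.

Each $\alpha\in\mathfrak M$ factors through a unique smallest effective divisor on $\mathbb P^1$, of degree $\deg\alpha$; see [Sa, §3]. Since $h\le d_i$, we have $S(\alpha)=q^{2D+n}S^\natural(\alpha)$, where $S^\natural$ is the normalised complete sum. It is multiplicative in the divisor. For a primitive $\alpha$ on the $l$-th power of a place $v$, the classical estimates give $S^\natural(\alpha)\ll|v|^{-n/2}$ if $l=1$, and $S^\natural(\alpha)\ll\prod_i|v|^{-l/k_i}=|v|^{-2l}$ in general. In both (U) and (E) we have $n\ge5$. Hence
$$\sum_{\Delta\ne0}q^{(\deg\Delta)/4}\sum_{\alpha\text{ primitive on }\Delta}|S^\natural(\alpha)|=\prod_v\big(1+O(|v|^{-5/4})\big)-1\ll q^{-1/4},\tag{2.2}$$
where $\Delta$ runs over effective divisors. So $\mathfrak S(f)=1+O(q^{-1/4})$, and the major arcs contribute $q^{D+n-1}(\mathfrak S(f)+O(q^{-h/4}))$.

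### Linear spaces and degenerate points

We view $\Pi\in\Upsilon$ as a subspace of $\mathcal V$, of dimension $\rho$. On each pair we use the coordinates $\xi=\zeta x_i$ and $\nu=x_j-\zeta x_i$. After relabelling,
$$\Pi=\{\boldsymbol\nu=0\},\qquad F=\sum_{i\le n/2}a_i\big((\xi_i+\nu_i)^{k_i}-\xi_i^{k_i}\big).\tag{2.3}$$

Consider a family of disjoint blocks in $\{1,\dots,n\}$, each of size at least $2$ and with constant exponent, which is not a partition of $\{1,\dots,n\}$ into pairs. Impose that $x_i=0$ outside the blocks, and that the $x_i$ in each block have a common factor of degree at least $d_i-\theta D$. Let $X\subset\mathcal V$ be the union of all these closed sets. It contains $0$ and the intersection of any two members of $\Upsilon$. The reciprocals of the exponents of the blocks add up to at most $1-1/(2L)$, so
$$\dim X\le D-D/(4L)-2\theta D+O(1).\tag{2.4}$$

### Reduction to large fields

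We write $O_*$ or $\ll_*$ for an estimate in which $F,D,f$ are fixed and $\mathbb F_q$ runs over the finite extensions of a field of definition. The implied constant may depend on everything except the extension.

**Proposition 2.1.** *Assume (U) or (E). For large $p$ and $D$ we have*
$$I(f)=\mathbf 1_{f=0}\,\omega q^\rho+O_*(q^{(1-\delta)D}).$$

*Deduction of Theorem 1.2.* Let $n_e(\alpha)=\#\{v\in V_e:\alpha(vV_{D-e})=0\}$. For $e\le h$ this equals $q^{\max(0,e+1-\deg\alpha)}$, so
$$(q-1)\mathbf 1_{\mathfrak M}=n_h-qn_{h-1}+q-1.$$
Averaging over scalar multiples of $\alpha$ turns character sums into point counts. It follows that $(q-1)^2q^{D+1}(I(f)-\mathbf 1_{f=0}\omega q^\rho)$ is a signed sum of $O(1)$ point counts. Each variety involved is given by $O(D)$ equations of bounded degree in $O(D)$ variables.

By Bombieri [Bo], the zeta function of a variety given by $m$ equations of degree at most $e$ in $\mathbb A^N$ has at most $(4e+9)^{N+m}$ zeros and poles. Over the extension of degree $j$, our quantity is therefore $\sum\pm\lambda^j$, with at most $C^D$ terms. After cancelling equal terms, Proposition 2.1 forces $|\lambda|\le q^{(2-\delta)D+3}$. So the error in Proposition 2.1 is $O(C^Dq^{(1-\delta)D})$, with $C$ depending only on the exponents. Since $q\ge p$ is large, we can absorb $C^D$ by decreasing $\delta$. ∎

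## 3. Localising exponential sums

Let $U$ be an affine variety over $\mathbb F_q$, and let $G$ be a regular function on $U$. Let $i:H\to U$ be its zero scheme and $j$ the open complement. Define
$$\mathcal W=\operatorname{cone}\big(\mathbb Q_{\ell,H}(-1)[-2]\to i^!\mathbb Q_{\ell,U}\big),$$
extended by zero to $U$, where the arrow is the Gysin map.

The formation of $\mathcal W$ commutes with smooth pullback. By relative purity, $\mathcal W$ vanishes at any point near which $U$ is étale locally a product $U_1\times U_2$, with $U_1$ smooth and $dG\ne0$ along $U_1$.

Since $j$ is affine, $Rj_*$ is right exact for the perverse $t$-structure [BBD, 4.1.1]. So $\mathcal W[\dim U+2]\in{}^pD^{\le0}$. For locally closed $Y\subset U$ this gives
$$H^m_c(Y_\kappa,\mathcal W)=0\qquad\text{for }m>\dim U+\dim(Y\cap\operatorname{supp}\mathcal W)+2.\tag{3.1}$$

Let $T(Y)$ be the alternating trace of Frobenius on $H_c^*(Y_\kappa,\mathcal W)$. Call $Y$ *admissible* if each $H^m_c(Y_\kappa,\mathcal W)$ has weights at most $m+1$.

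**Lemma 3.1.** *Suppose that $U$ is closed in $B\times\mathbb A^N$ and stable under a linear action of $\mathbb G_m$ on $\mathbb A^N$ with positive weights. Suppose that $G$ is homogeneous of positive weight. Let $Y$ be the preimage in $U$ of a locally closed subset of $B$. Then $Y$ is admissible, and*
$$T(Y)=-\sum_{\lambda\in\mathbb F_q^\times}\sum_{y\in Y(\mathbb F_q)}\psi(\lambda G(y)).$$

*Proof.* Let $\pi:U\to B$ be the projection and $e$ the zero section. The contraction principle states that $R\pi_!\mathcal K\cong e^!\mathcal K$ for every $\mathbb G_m$-equivariant complex $\mathcal K$. It is the attracting case of Braden's theorem [Br, Ri].

Take $\mathcal K=Rj_*\mathbb Q_\ell$. Since $G$ vanishes on the zero section, $e^!\mathcal K=0$. Hence $R\pi_!i_*i^!\mathbb Q_\ell\cong R\pi_!\mathbb Q_\ell$, and there is a triangle
$$R\Gamma_c(Y\cap H,\mathbb Q_\ell)(-1)[-2]\to R\Gamma_c(Y,\mathbb Q_\ell)\to R\Gamma_c(Y,\mathcal W).$$
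Deligne's theorem [De] gives admissibility, and the trace is $\#Y(\mathbb F_q)-q\,\#(Y\cap H)(\mathbb F_q)$. ∎

The weights of $\mathcal W$ can exceed its degrees, so (3.1) alone does not bound $T(Y)$. The next lemma deals with this.

Fix an integer $m_0$ and put $m_1=\dim U+m_0$. Call a constructible set *negligible* if it meets $\operatorname{supp}\mathcal W$ in dimension at most $m_0$. For locally closed sets, write $Y\approx Y'$ if their symmetric difference is negligible. Let $T^\sharp(Y)$ be the part of $T(Y)$ coming from degrees greater than $m_1+12$.

**Lemma 3.2.** *Let $U^*\subset U$ be closed and admissible. Suppose that $U^*=U_1\sqcup\dots\sqcup U_l\sqcup U_0$, where each $U_i$ with $i\ge1$ is closed in $U^*\setminus(U_1\cup\dots\cup U_{i-1})$. Suppose that $U_i\approx Y_i$ for $0\le i\le l$, and that $Y_1,\dots,Y_l$ are admissible. Then*
$$T(U^*)=T(Y_1)+\dots+T(Y_l)+T^\sharp(Y_0)+O_*(q^{m_1/2+11}).$$
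*If $Y_0$ is admissible, we may replace $T^\sharp(Y_0)$ by $T(Y_0)$.*

*Proof.* By excision and (3.1), the sets $U_i$, $U_i\cap Y_i$ and $Y_i$ have the same cohomology in degrees greater than $m_1+3$.

Fix a Frobenius eigenvalue of weight greater than $m_1+22$, and pass to its generalised eigenspaces. The cohomology of an admissible set then vanishes in degrees up to $m_1+21$. So that of $U^*$ and of $U_1\cup\dots\cup U_l$ vanishes in degrees $m_1+4$ to $m_1+21$. That of $U_0$ therefore vanishes in degrees $m_1+5$ to $m_1+21$.

All the excision sequences thus break at degree $m_1+12$. Taking Euler characteristics above that degree shows that the eigenvalue cancels from the asserted formula. The remaining eigenvalues contribute the error term. The last assertion is clear. ∎

## 4. Estimates for critical loci

Let $\alpha\in V_D^*$ and $k\mid D$. We call $x\in V_{D/k}$ *critical* for $\alpha$ if $\alpha(x^{k-1}V_{D/k})=0$.

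Suppose that $\alpha$ and boundedly many non-zero critical $x_i\in V_{D/k_i}$ are defined over a finitely generated extension of $\kappa$. After a substitution from $\mathrm{GL}_2(\kappa)$, we may assume that no $x_i$ vanishes at infinity. Then $\alpha$ is given by a unique proper rational function
$$\varphi_i=P_i/x_i^{k_i-1}.$$
Let $g_i$ be the monic polynomial of least degree, over an algebraic closure, for which $g_i^{k_i-1}\varphi_i$ is a polynomial. Then $x_i=g_iw_i$, where $\deg w_i=E_i/k_i$ and $E_i=D-k_i\deg g_i$.

Let $K_0$ be generated over $\kappa$ by $\alpha$ and the roots of the $g_i$. Then $\varphi_i\in K_0(t)$. For a finitely generated field $K\supset K_0$, put
$$\mathcal T(K)=\{\partial\alpha:\partial\in\operatorname{Der}_\kappa K\}\subset V_D^*\otimes K .$$
Derivations act on $K(t)$ with $\partial t=0$. Recall that $\dim\operatorname{Der}_\kappa K=\operatorname{trdeg}_\kappa K$.

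**Lemma 4.1.**

1. *The space $\mathcal T(K)$ annihilates each $g_i^{k_i}V_{E_i}$.*
2. *We have $\dim\mathcal T(K)\le(k_i-1)\deg g_i+\#\{\text{distinct roots of }g_i\}$.*
3. *There is a set of $O(D/p)$ roots of the $g_i$ such that a derivation killing $\alpha$ kills all the other roots. In particular, $\operatorname{trdeg}K_0\le\dim\mathcal T(K_0)+O(D/p)$.*

*Proof.* The functional $\partial\alpha$ is given by $\partial\varphi_i$. At a pole $\tau$ of $\varphi_i$ of order $m$, the function $\partial\varphi_i$ has a pole of order at most $m+1\le k_i\lceil m/(k_i-1)\rceil$. This proves (1) and (2).

If $\partial\alpha=0$, then $\partial\varphi_i=0$ by (2.1). The coefficient of $(t-\tau)^{-m-1}$ gives $m\,\partial\tau=0$. Only $O(D/p)$ poles have $p\mid m$. ∎

**Lemma 4.2.** *Let $c_i\ne0$ and $c_0$ be polynomials over a field of characteristic $p$. Suppose that $\sum1/k_i\le2$ and $e_i\le D$. Then*
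$$\dim\Big\{(w_i)\in\prod V_{e_i}:\sum c_iw_i^{k_i}=c_0\Big\}\le\tfrac12\sum e_i+O(1+D/p).$$

*Proof.* Write $\epsilon$ for any quantity that is $O(1+D/p)$. We first treat $\sum_{i\le k}w_i^k=\sum_{i>k}w_i^k$ in $V_e^{2k}$.

Consider the variety of $\alpha\in V_{ke}^*$ together with $k$ critical points. By Lemma 4.1, a point of it has transcendence degree at most
$$ke-\max E_i+\sum E_i/k+\epsilon\le ke+\epsilon.$$
Let $Y\subset V_e^k$ be irreducible, and let $J$ be the differential of $\sum_{i\le k} w_i^k$ at its generic point. The $w_i$ are critical for every $\alpha$ annihilating the image of $J$. Hence $\dim Y\le\operatorname{rank}J+\epsilon$, and so $\dim\ker J\le ke-\dim Y+\epsilon$.

Let a component of the solution set project onto $Y_1$ and $Y_2$ in the two halves. Its dimension is at most $\dim Y_2+ke-\dim Y_1+\epsilon$. Averaging with the symmetric bound gives $ke+\epsilon$.

In general we may specialise the $c_i$ to a finite field without changing the dimension. We count points over its extensions by orthogonality and apply Hölder's inequality with exponents $2k_i$. The $2k_i$-th moment of the $i$-th sum counts solutions of the equation just treated, whatever $c_i$ is. The Lang–Weil estimate completes the proof. ∎

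Let $\mathcal C$ be the variety of triples $(\mathbf x,z,\alpha)\in\mathcal V\times\mathbb A^1\times V_D^*$ such that
$$F(\mathbf x)=z^Lf\quad\text{and every }x_i\text{ is critical for }\alpha .$$
When $f=0$ we omit the variable $z$. At a point with $\mathbf x\ne0$, put $E=\max_{x_i\ne0}E_i$. We apply Lemma 4.2 to the $w_i$ over $K_0(z)$. Together with Lemma 4.1, this bounds the transcendence degree of the point by
$$\dim\mathcal T(K_0)+\tfrac12\sum_{x_i\ne0}\frac{E_i}{k_i}+O(1+D/p),\qquad\text{where }\dim\mathcal T(K_0)\le D-E.\tag{4.1}$$
In particular,
$$\dim\mathcal C\le D+O(1+D/p).\tag{4.2}$$

### Families of nearly maximal dimension

We shall need to show that various subsets of $\mathcal C$ have dimension at most $(1-\delta)D$ for large $p$ and $D$. If such a statement fails, there is a sequence of counterexamples with $p,D\to\infty$ and dimension $D-o(D)$. We pass to generic points and argue along a non-principal ultrafilter, suppressing the index. We refer to such a sequence as a *nearly maximal point*.

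**Lemma 4.3.** *At a nearly maximal point of $\mathcal C$ with $\mathbf x\ne0$, either $E=o(D)$ or one of the following holds.*

- (i) *The exponents are unequal and $\deg\alpha=o(D)$.*
- (ii) *The exponents all equal $k$, and $\alpha$ annihilates all multiples of $g^{k-1}$, for some common factor $g$ of the $x_i$.*

*Proof.* Suppose that $E\gg D$. Near equality in (4.1) forces all $x_i\ne0$, all $E_i=E-o(D)$, and $\dim\mathcal T(K_0)=D-E-o(D)$.

By Lemma 4.1(1), any two of the spaces $g_i^{k_i}V_{E_i}$ then meet in dimension at least $E-o(D)$. Thus
$$\deg\operatorname{lcm}(g_i^{k_i},g_j^{k_j})\le D-E+o(D)\le D.$$
If the exponents are equal, (2.1) gives $\varphi_i=\varphi_j$ for all $i,j$, and (ii) follows.

Suppose instead that $k_i<k_j$. By Lemma 4.1(2), $g_i$ has at least $(D-E)/k_i-o(D)$ distinct roots. At least $(D-E)(1/k_i-1/k_j)-o(D)$ of them are not roots of $g_j$. The last display then gives $D-E=o(D)$, which implies (i). ∎

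## 5. Independence of critical points

In this section we take a nearly maximal point with $\mathbf x\ne0$ and $E=o(D)$, and we ignore the coordinates that vanish. Let $K=K_0(\mathbf x,z)$.

A derivation killing $\alpha$ is determined by its values on $z$, the coefficients of the $w_i$, and $O(D/p)$ roots. So $\mathcal T(K)$ has codimension $h_0=o(D)$. By Lemma 4.1(2), each $x_i$ has $d_i-o(D)$ simple roots.

Inside the ultraproduct of the fields $K(t)$, let $\mathbb K$ be the subfield of *small* functions, meaning those of degree $o(D)$. It has characteristic zero. Write $i\sim j$ if $x_i^{k_i}/x_j^{k_j}\in\mathbb K$. Counting simple roots shows that in this case $k_i=k_j$ and $x_i/x_j\in\mathbb K$. All indices with $k_i=2$ are equivalent, since their functions $\varphi_i$ coincide by (2.1).

### Commuting flows

Choose $h_0$ points of $\kappa$ at which no non-zero element of the annihilator of $\mathcal T(K)$ vanishes simultaneously. Let $\varrho\in\kappa[t]$ have these points as its roots. The elements $\alpha(\varrho t^m)$, for $0\le m\le D-h_0$, have independent differentials. We extend them to a separating transcendence basis of $K$. Linear combinations of the partial derivatives give commuting derivations $\partial_s$, for $s\in\kappa$, with
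$$\partial_s\,\alpha(\varrho t^m)=s^m .$$

Fix an index and drop it from the notation. Let $\tilde\varphi$ be the proper part of $\varrho\varphi$. Then $\partial_s\tilde\varphi-1/(t-s)=O(t^{h_0-D-2})$ at infinity, and $x^k\partial_s\tilde\varphi$ is a polynomial. Hence
$$\lambda_s=x^k\Big(\partial_s\tilde\varphi-\frac1{t-s}\Big)$$
is small. Its only possible finite pole is a simple one at $s$, with residue $-x(s)^k$.

Fix $s_0$ that is a root of no $x_i$. Put $\partial=\partial_{s_0}$ and $\lambda=\lambda_{s_0}$. The non-zero small polynomial $\lambda^*=(t-s_0)\lambda$ satisfies
$$\lambda^*\equiv-(k-1)(t-s_0)\varrho P\,\partial x\pmod x.\tag{5.1}$$
This has the following consequence.

**(5.2)** *If $w$ is a non-zero small polynomial and $m$ is fixed, then $x\nmid w(\partial x)^m$.*

Put $\eta=x^k/\lambda$ and $\mu_s=\lambda_s/\lambda\in\mathbb K$. The identity $\partial_s\partial\tilde\varphi=\partial\partial_s\tilde\varphi$ reads $\partial_s(1/\eta)=\partial(\mu_s/\eta)$, or
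$$\partial_s\eta=\mu_s\,\partial\eta-\eta\,\partial\mu_s .\tag{5.3}$$
For all but finitely many $s$, the function $\mu_s$ has a simple pole at $t=s$ with residue $-\eta(s)$.

**Lemma 5.1.** *Choose one index from each equivalence class. Then the following functions are linearly independent over $\mathbb K$:*

- *$\partial^a(x_i^{k_i})$, for $k_i\ge3$ and $a\ge0$;*
- *$x_i^2$, if some chosen index has $k_i=2$;*
- *$f$, if $f\ne0$.*

*Proof.* Let $\mathfrak w=\mathbb K[[u]]$, with bracket $[A,B]=AB_u-BA_u$. If $A$ and $B$ have distinct orders $l$ and $m$, then $[A,B]$ has order $l+m-1$. This gives three facts.

- (a) A closed infinite-dimensional subalgebra containing an element of order $0$ is all of $\mathfrak w$.
- (b) A non-zero closed ideal is all of $\mathfrak w$.
- (c) A finite-dimensional subalgebra containing an element of order $0$ has no non-zero element of order $l\ge3$. Otherwise it would contain elements of orders $l-1$ and $2l-2>l$, and so on.

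Let $\mathfrak L$ be the product of one copy of $\mathfrak w$ for each chosen index and, if $f\ne0$, a central copy of $\mathbb K$. For a function $y$ write $\hat y=\sum_a(\partial^ay)u^a/a!$. Let $\boldsymbol\eta=((\hat\eta_i)_i,f)$ and $\boldsymbol\mu_s=((\hat\mu_{s,i})_i,0)$.

A *relation* is a $\mathbb K$-linear form $w$ in finitely many coefficients of $\mathfrak L$ such that $\langle w,\boldsymbol\eta\rangle=0$. Let $\mathfrak g\subset\mathfrak L$ be the common kernel of all relations. Then $\mathfrak g$ is closed, and the relations are exactly the forms vanishing on $\mathfrak g$. The spaces here are linearly compact, so projections of closed subspaces are closed.

*Step 1: $\mathfrak g$ is a subalgebra.* By (5.3), we have $\partial_s\boldsymbol\eta=[\boldsymbol\mu_s,\boldsymbol\eta]$. Applying $\partial_s$ to a relation $w$ produces another relation. Hence, for $\mathsf a\in\mathfrak g$,
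$$\langle\partial_sw,\mathsf a\rangle+\langle w,[\boldsymbol\mu_s,\mathsf a]\rangle=0 .$$
Take the residue at $t=s$. For all but finitely many $s$, this shows that the rational function $\langle w,[\boldsymbol\eta,\mathsf a]\rangle$ vanishes at $s$. So it vanishes identically, and $\langle w,[\,\cdot\,,\mathsf a]\rangle$ is a relation. It therefore vanishes on $\mathfrak g$, which proves that $[\mathfrak g,\mathfrak g]\subset\mathfrak g$.

*Step 2: if $k_i\ge3$, the projection $\mathfrak g_i$ equals $\mathfrak w$.* It contains an element of order $0$, since $\eta_i\ne0$. Suppose that it is finite-dimensional. By (c), $\partial^k\eta$ is then a $\mathbb K$-linear combination of $\eta$, $\partial\eta$ and $\partial^2\eta$. Clear denominators and reduce modulo $x$. As $k\ge3$, we find that $x$ divides $w(\partial x)^k$ for a non-zero small $w$, contrary to (5.2). Now apply (a).

*Step 3: if $k_i\ge3$ and $j$ is any other factor, the kernel $\mathfrak n_j$ of $\mathfrak g\to\mathfrak g_j$ maps onto $\mathfrak g_i$.* By (b), the only alternative is that it maps to zero. In that case $\mathsf a_j$ determines $\mathsf a_i$ for $\mathsf a\in\mathfrak g$, so $\mathfrak g_j$ is infinite-dimensional.

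Let $\mathfrak g'$ be the subalgebra of $\mathfrak g$ on which $\mathsf a_i$ has zero constant term. Since $i\not\sim j$, it contains an element whose $j$-th component has order $0$. By (a), $\mathfrak g'$ maps onto the $j$-th factor. Since $\mathsf a_j$ determines $\mathsf a_i$, we get $\mathfrak g'=\mathfrak g$, contradicting Step 2.

Finally, suppose that $k_i\ge3$. An iterated bracket of suitable elements of the $\mathfrak n_j$ gives a non-zero element of $\mathfrak g$ supported in the $i$-th factor. By (b), $\mathfrak g$ contains that factor, so no relation involves it. The only relation left to exclude is $f=wx^2$ with $w\in\mathbb K^\times$. This would give $2w\,\partial x=-x\,\partial w$, contrary to (5.2). ∎

**Lemma 5.2.** *If $i\not\sim j$, then $\deg\gcd(x_i,x_j)=o(D)$.*

*Proof.* By (5.3), we have $\partial_sx-\mu_s\partial x\in\mathbb Kx$. So all but $o(D)$ simple roots $\tau$ of $x$ satisfy $\partial_s\tau=\mu_s(\tau)\partial\tau$. By (5.1), all but $o(D)$ of them also have $\partial\tau\ne0$.

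If $x_i$ and $x_j$ have $\gg D$ common roots, the small function $\mu_{s,i}-\mu_{s,j}$ has $\gg D$ zeros, and so it vanishes. Taking residues at $s$, and letting $s$ vary, gives $\eta_i=\eta_j$. Hence $i\sim j$. ∎

We now collect what is needed later. The statement is unaffected by our substitution from $\mathrm{GL}_2(\kappa)$.

**Proposition 5.3.** *A nearly maximal point of $\mathcal C$ with $\mathbf x\ne0$ that satisfies neither (i) nor (ii) of Lemma 4.3 has the following properties.*

1. *We have $z=0$, and $\mathbf x$ lies in $X$ or in some $\Pi\in\Upsilon$.*
2. *If the exponents are equal, then $\deg\gcd(\mathbf x)=o(D)$.*
3. *Suppose that $\mathbf x\in\Pi\setminus X$, with coordinates $\xi_i$ as in (2.3). Let $0\le e=o(D)$, with $e=0$ if some exponent is $2$. Suppose that $v_i\in V_{d_i+e}\otimes K$ satisfy*
$$\sum_iv_i\xi_i^{k_i-1}\in Kf,\qquad\alpha\big(\xi_i^{k_i-2}v_iV_{d_i-e}\big)=0\quad\text{for all }i .$$
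*Then every $v_i$ is zero.*

*Proof.* By Lemma 4.3, we have $E=o(D)$. Lemma 5.1 shows that $z=0$, and that $\sum a_ix_i^{k_i}$ vanishes over each class separately. So each class has at least two members, and they share a factor of degree $d_i-o(D)$. If the classes partition $\{1,\dots,n\}$ into pairs, then $\mathbf x$ lies in some $\Pi$. Otherwise $\mathbf x\in X$. This proves (1).

Suppose that the exponents are equal and there is a single class. Then the denominator of $\varphi_i-\varphi_j$ has degree at most $(k-1)D/k+o(D)$. So the $\varphi_i$ coincide, and (ii) holds. Thus there are at least two classes, and (2) follows from Lemma 5.2.

In (3) the $\xi_i$ are non-zero and pairwise inequivalent. The hypothesis says that $\operatorname{Res}(P_iv_iw/\xi_i)=0$ for all $w\in V_{d_i-e}$. So $P_iv_i$ is congruent modulo $\xi_i$ to a small polynomial, which is zero if $e=0$. Multiplying (5.1) by $v_i$ gives $v_i\in\mathbb K\xi_i+\mathbb K\,\partial\xi_i$, and $v_i\in\mathbb K\xi_i$ if $e=0$. Now apply Lemma 5.1. ∎

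## 6. Endgame for unequal exponents

We prove Proposition 2.1 in case (U). Take
$$U=\mathcal V\times\mathbb A^1\times V_D^*,\qquad G=\alpha\big(F(\mathbf x)-z^Lf\big),$$
again omitting $z$ if $f=0$. Then $\mathcal W$ is supported on $\mathcal C$. With $m_0=\lfloor(1-\delta)D\rfloor$, the error in Lemma 3.2 is $O_*(q^{2D-\delta D/3})$.

By Lemma 3.1, the set $U$ and the closed sets
$$\mathcal A=\{\alpha\in\mathfrak M\},\qquad\mathcal B=\{\mathbf x\in X,\ z=0\}$$
are admissible. For $\mathcal A$ we scale $(\mathbf x,z)$, and for the other two we scale $\alpha$. By (2.4), $\mathcal A\cap\mathcal B$ is negligible and $T(\mathcal B)\ll_*q^{2D-\delta D}$.

Fix $\Pi\in\Upsilon$. Since $F$ vanishes on $\Pi$, we may write $\alpha(F(\mathbf x))=\sum_{l\le\rho}u_lu_l^*$, where the $u_l$ are the coefficients of $\boldsymbol\nu$. On $\Pi$, the $u_l^*$ are the functions $\alpha(\xi_i^{k_i-1}t^m)$, up to non-zero constants. Consider the map
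$$\Theta=(\mathbf u,\mathbf u^*,z,\alpha(f)),$$
with the last two entries omitted if $f=0$. Let $\mathcal P_\Pi$ be the set of points of $\mathcal C\setminus(\mathcal A\cup\mathcal B)$ with $\mathbf x\in\Pi$ at which $\Theta$ is smooth.

A failure of smoothness at a point with $\mathbf x\in\Pi$ produces a non-zero solution $(v_i)$ of the equations in Proposition 5.3(3), with $e=0$. So that proposition gives
$$U\setminus(\mathcal A\cup\mathcal B)\approx\bigsqcup_\Pi\mathcal P_\Pi .$$

Near $\mathcal P_\Pi$, the complex $\mathcal W$ is pulled back by $\Theta$ from the model function $\sum u_lu_l^*-z^Ly$. For fixed $y$, the complex of the model is supported at the single point $\mathbf u=\mathbf u^*=z=0$. Lemma 3.1, with $y$ as the base, shows that its stalk has weights at most $m+1$ in degree $m$. By [De], $\mathcal P_\Pi$ is admissible.

To evaluate $T(\mathcal P_\Pi)$ we use the linearised phase
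$$G^\flat=\alpha\Big(\sum_ia_ik_i\nu_i\xi_i^{k_i-1}-z^Lf\Big).$$
It has the same critical points on $U^*=\{\boldsymbol\nu=0\}$ as $G$. Near $\mathcal P_\Pi$ it is a smooth pullback of the same model, with the same value of $y$. So it has the same trace $T(\mathcal P_\Pi)$.

For $G^\flat$ we may scale $\alpha$, and we may also scale $(\boldsymbol\xi,z)$ with $\boldsymbol\nu$ and $\alpha$ fixed. Hence $U^*$, $U^*\cap\mathcal A$ and $U^*\cap\mathcal B$ are admissible for $G^\flat$. The first has trace $-(q-1)q^{D+1+\rho}$, and the other two have trace $O_*(q^{2D-\delta D})$. Lemma 3.2 yields
$$T(\mathcal P_\Pi)=-(q-1)q^{D+1+\rho}+O_*(q^{2D-\delta D})$$
over any field of definition of $\Pi$.

We return to $G$ and apply Lemma 3.2 once more. Only the spaces defined over $\mathbb F_q$ contribute, so
$$q^{-D-1}\sum_{\alpha\notin\mathfrak M}S(\alpha)\sum_z\psi(-z^L\alpha(f))=\omega q^\rho+O_*(q^{D-\delta D}).$$
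If $f=0$ there is no sum over $z$, and this is the required estimate for $I(0)$. If $f\ne0$, rescaling $\mathbf x$ and $\alpha$ shows that the left side equals $I(0)+(q-1)I(f)$. Subtracting gives the estimate for $I(f)$. ∎

## 7. Poisson summation for equal exponents

From now on we assume (E), so that $n=2k$ and $D=kd$. The argument of §6 fails here, because alternative (ii) of Lemma 4.3 occurs on the minor arcs. Put
$$\gamma=\lfloor\theta D/(10k)\rfloor,\qquad R=D-\gamma,\qquad Z=R-d-2 .$$
Let $\mathcal R$ be the variety of monic square-free polynomials $r$ of degree $R$, and let
$$Y=\{(r,\mathbf y)\in\mathcal R\times V_{R-1}^n:\ r\mid F(\mathbf y)\}.$$
Define
$$N_1=\#\{(r,\mathbf x)\in Y(\mathbb F_q):\mathbf x\in\mathcal V\},\qquad N_0=q^{n(d+1-R)}\,\#Y(\mathbb F_q).$$

**Proposition 7.1.** *We have $N_1-N_0=\omega q^\rho\,\#\mathcal R(\mathbb F_q)+O_*(q^{R+D-\delta D})$.*

### 7.1. Deduction of Proposition 2.1

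Expand $N_1$ and $N_0$ in the characters $\alpha=b/r$. These are the functionals with $\alpha(rV_\gamma)=0$. Such an $\alpha$ has $\deg\alpha\le\gamma$ exactly when its reduced denominator has degree at most $\gamma$. These terms contribute equally to $N_1$ and $N_0$.

By (2.2), the other terms of $N_0$ total $O(q^{2D+n-5\gamma/4})$. This is acceptable, since $R+D=2D-\gamma$. The other terms of $N_1$ total
$$q^{-R}\sum_{\deg\alpha>\gamma}m(\alpha)S(\alpha),\qquad m(\alpha)=\#\{r\in\mathcal R(\mathbb F_q):\alpha(rV_\gamma)=0\}.$$
Here $m(\alpha)\le q^{R-\gamma}$, because the $\gamma+1$ linear conditions on $r\in V_R$ are independent. So (2.2) also disposes of $\alpha\in\mathfrak M$.

For $\alpha\notin\mathfrak M$ we detect square-freeness by Möbius inversion, writing $r=l^2r'$. If $\deg l\le2\gamma$, the conditions on the monic polynomial $r'$ are independent, since otherwise $\deg\alpha\le5\gamma+1$. Larger $l$ contribute $O(q^{R-2\gamma})$. Hence
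$$m(\alpha)=q^{-\gamma-1}\#\mathcal R(\mathbb F_q)+O(q^{R-2\gamma}).$$
As $S(\alpha)\ge0$, we conclude that
$$N_1-N_0=\#\mathcal R(\mathbb F_q)\,I(0)\big(1+O(q^{1-\gamma})\big)+O(q^{R+D-\delta D}).$$
So Proposition 7.1 implies Proposition 2.1 in case (E).

### 7.2. The support

Take
$$U=Y\times V_Z^n,\qquad G=\langle\mathbf c,\mathbf y\rangle=\operatorname{Res}(\mathbf c\cdot\mathbf y/r).$$
The annihilator of $V_Z$ under this pairing is $V_d$. Put $Q=-(q-1)q^{n(Z+1)}$. Lemma 3.1 applies both to scaling $\mathbf c$ and to scaling $\mathbf y$, and it gives
$$T(U)=QN_1,\qquad T(\{\mathbf c=0\})=QN_0 .$$
We have $\dim U=nR+n(Z+1)$. With $m_0=\lfloor2R-\delta D\rfloor$, the error in Lemma 3.2, divided by $Q$, is $O_*(q^{R+D-\delta D/3})$.

After ordering the roots $\tau$ of $r$, the variety $Y$ becomes the product of the space of roots with $R$ copies of the cone $\{F=0\}\subset\mathbb A^n$. This cone is smooth away from its vertex, and $G=\sum_\tau\mathbf c(\tau)\cdot\mathbf y(\tau)/r'(\tau)$.

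Differentiating in $\mathbf c$ shows that $\mathbf y=\mathbf x\in\mathcal V$ on the support of $\mathcal W$. Since $\langle\mathbf c,\mathbf x\rangle=0$ for every $r$, the derivative of $G$ in a root $\tau$ is then $-\mathbf c(\tau)\cdot\mathbf x'(\tau)/r'(\tau)$. Differentiating along the smooth part of each cone as well, we see that $\mathcal W$ is supported on the set $\Sigma$ of triples $(r,\mathbf x,\mathbf c)$, with $\mathbf x\in\mathcal V$, such that
$$\mathbf c(\tau)=b_\tau\nabla F(\mathbf x(\tau))\quad\text{and}\quad b_\tau\,\big(F(\mathbf x)\big)'(\tau)=0\tag{7.1}$$
for some scalar $b_\tau$, at each root $\tau$ with $\mathbf x(\tau)\ne0$.

Take a point of $\Sigma$ with $\mathbf x\neq 0$ and $\mathbf c\ne0$. Write $r=r_1r_2$ with $r_2=\gcd(r,\mathbf x)$, and put $R_i=\deg r_i$.

We claim that $F(\mathbf x)=0$. Indeed, $F(\mathbf x)$ is divisible by $r$, and it has a multiple zero at each root of $r$ where $\mathbf c(\tau)\ne0$. There are at least $R-Z>\gamma$ such roots.

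Put $\tilde{\mathbf x}=\mathbf x/r_2$ and $\tilde d=d-R_2$. Define $b\in V_{R_1-1}$ by
$$\mathbf c\equiv b\,r_2\nabla F(\tilde{\mathbf x})\pmod{r_1}.$$
As $Z=R_1-\tilde d-2$, this congruence also determines $\mathbf c$. Let $\alpha'$ be the functional $b/r_1$ on $V_{k\tilde d+R_2}$, and let $\alpha=\alpha'(r_2\,\cdot)$ on $V_{k\tilde d}$. The bound $\deg\mathbf c\le Z$ shows that each $\tilde x_i$ is critical for $\alpha$. So $(\tilde{\mathbf x},\alpha)$ is a point of the variety $\mathcal C$ in degree $k\tilde d$.

**(7.2)** *The map $(r_1,b)\mapsto\alpha'$ is smooth at our point.*

To see this, let $v\ne0$ annihilate the image of the differential. Varying $b$ gives $v=r_1v_0$, where $0\le\deg v_0\le\gamma-(k-2)R_2$. Varying $r_1$ gives $r_1\mid bv_0$. Then $\mathbf c$ vanishes at $R-2\gamma>Z$ or more points, which is impossible.

Let $j(\mathbf x)=\deg\gcd(\mathbf x)$. Let $\mathcal D$ be the set of non-zero vectors
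$$\mathbf c=m\nabla F(\mathbf w),\qquad m\in V_{(k-1)j-\gamma-2},\quad\mathbf w\in V_{d-j}^n\text{ primitive},\quad F(\mathbf w)=0,\quad j\le\gamma .$$
It is locally closed, being cut out of the closed set of all multiples of such gradients, for any $j$, by an upper bound on $\deg\gcd(\mathbf c)$. Necessarily $j>\gamma/(k-1)$, so Lemma 4.2 gives
$$\dim\mathcal D\le R-\gamma/(k-1)+O(1+D/p).\tag{7.3}$$
This saving is the reason for using Poisson summation: the vector $\mathbf c$ does not record the common factor of $\mathbf x$.

**Lemma 7.2.** *Take a sequence of points of $\Sigma$ with $p,D\to\infty$, of transcendence degree at least $2R-o(D)$, and with $\mathbf c\wedge\nabla F(\mathbf x)\ne0$. Then $R_2=o(D)$, the conclusions of Proposition 5.3 hold for $(\tilde{\mathbf x},\alpha)$, and $\mathbf c\notin\mathcal D$.*

*Proof.* For given $r_2$ and $\alpha$, the pair $(r_1,b)$ has transcendence degree at most $2R_1-k\tilde d$, by (7.2). Using (4.2), we obtain
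$$2R-o(D)\le\operatorname{trdeg}(\tilde{\mathbf x},\alpha)+R_2+2R_1-k\tilde d\le2R-R_2+o(D).$$
So $R_2=o(D)$, and $(\tilde{\mathbf x},\alpha)$ is nearly maximal.

Suppose that (ii) of Lemma 4.3 holds, with $\tilde{\mathbf x}=g\mathbf w$ and $\mathbf w\in V_e^n$. Then $br_2g^{k-1}$ is congruent modulo $r_1$ to a polynomial $m$ of degree at most $Z-(k-1)e$. This gives $\mathbf c=m\nabla F(\mathbf w)$, which we have excluded. So Proposition 5.3 applies, and in particular $j(\mathbf x)=o(D)$.

Suppose that $\mathbf c\in\mathcal D$. Then $\mathbf c$ vanishes at no more than $k\gamma$ roots of $r$. By (7.1), the direction of $\mathbf x(\tau)$ is algebraic over $\kappa(r,\mathbf c)$ for at least $R_1-k\gamma>2d$ roots $\tau$. Two elements of $\mathcal V$ with these prescribed directions have zero wedge product. Such elements therefore form a space of dimension at most $j(\mathbf x)+1=o(D)$. Our point then has transcendence degree at most $R+\dim\mathcal D+o(D)$, contrary to (7.3). ∎

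Multiplying by the small factor $r_2$ does not change the equivalence classes of §5. So in Lemma 7.2 the point $\mathbf x$ itself lies in $X$ or in some $\Pi$.

### 7.3. The decomposition

Put $X^+=X\cup\{j(\mathbf x)>\gamma\}$. We remove three closed sets from $U$ in turn.

**The set $\{\mathbf y\in X^+\}$.** It is admissible, by scaling $\mathbf c$. The pairs $(r,\mathbf x)\in Y$ with $\mathbf x\in X^+$ have dimension at most $2R-\delta D$, as three cases show.

- If $\mathbf x\in X$, this follows from (2.4).
- If $j(\mathbf x)>\gamma$ and $F(\mathbf x)=0$, Lemma 4.2 gives the bound $R+D-(k-1)\gamma+O(1+D/p)$.
- If $j(\mathbf x)>\gamma$ and $F(\mathbf x)\ne0$, there are finitely many $r$ for each $\mathbf x$, and the bound is $2D-(2k-1)\gamma+O(1)$.

So this set has trace $O_*(|Q|q^{R+D-\delta D})$.

**The set $\{\mathbf c=0\}$.** It is admissible, and we have just seen that it meets the first set negligibly.

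**The set $\{\mathbf y\in\mathcal V,\ \mathbf c\wedge\nabla F(\mathbf y)=0\}$.** We claim that its part outside the first two sets is $\approx\{\mathbf c\in\mathcal D\}$.

A point of $\Sigma$ in that part has $F(\mathbf x)=0$ and $j(\mathbf x)\le\gamma$, so $\mathbf c\in\mathcal D$. Any other point of $\Sigma$ with $\mathbf c\in\mathcal D$ is of one of three kinds.

- It has $\mathbf x=0$. These points are negligible by (7.3).
- It has $\mathbf c\wedge\nabla F(\mathbf x)\ne0$. These are negligible by Lemma 7.2.
- It has $\mathbf x\neq 0$ and $\mathbf c\wedge\nabla F(\mathbf x)=0$. Then $j(\mathbf x)\le\gamma$, so $\mathbf x\in X$. These have dimension at most $R+\dim X+k\gamma$, and are negligible by (2.4).

This proves the claim. The set $\{\mathbf c\in\mathcal D\}$ is admissible, by scaling $\mathbf y$, and its trace is a sum of complete exponential sums over $\mathbf y$ modulo $r$. At a prime $\varpi\mid r$, the local sum is $O(|\varpi|^k)$ if $\varpi\nmid\mathbf c$, by Weil's bound, and it is $O(|\varpi|^{2k-1})$ otherwise. Hence
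$$Q^{-1}T(\{\mathbf c\in\mathcal D\})\ll_*q^{n(d+1-R)}\cdot q^{2R}\cdot q^{kR+k^2\gamma}\ll_*q^{R+D-\delta D}.$$

Finally, let $\mathcal P_\Pi$ be the set of points of $\Sigma$ with $\mathbf x\in\Pi\setminus X^+$ and $\mathbf c\wedge\nabla F(\mathbf x)\ne0$. By Lemma 7.2, what remains of $U$ is $\approx\bigsqcup_\Pi\mathcal P_\Pi$. Lemma 3.2 gives
$$N_1-N_0=Q^{-1}\sum_{\Pi\text{ defined over }\mathbb F_q}T^\sharp(\mathcal P_\Pi)+O_*(q^{R+D-\delta D}).\tag{7.4}$$

## 8. Contribution from linear spaces

Fix $\Pi\in\Upsilon$ and work over a field of definition. Write $\mathbf y=(\boldsymbol\xi,\boldsymbol\nu)$ as in (2.3), and let $\mathbf c=(\mathbf c^\xi,\mathbf c^\nu)$ be the dual coordinates. Let $\mathcal E=\operatorname{End}(V_{R-1}^k)$. On $U'=U\times\mathcal E$ we consider the phase
$$G'=\langle\mathbf c^\xi,\boldsymbol\xi-\Lambda\boldsymbol\nu\rangle+\langle\mathbf c^\nu,\boldsymbol\nu\rangle,\qquad\Lambda\in\mathcal E,$$
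with associated complex $\mathcal W'$. On $U'$ we replace $m_0$ by $m_0+\dim\mathcal E$. We shall see that this problem has the same contribution from $\Pi$, and that its total can be computed directly.

### 8.1. Comparison

At a point of $\Sigma$ with $0\ne\mathbf x\in\Pi$, condition (7.1) gives $\mathbf c^\xi\equiv0\pmod{r_1}$. Hence $\mathbf c^\xi=0$.

**Lemma 8.1.** *There is an open set $\mathcal P^\circ\subset\mathcal P_\Pi$, with complement of dimension at most $2R-\delta D$, such that the restriction of $\mathcal W'$ to $\mathcal P^\circ\times\mathcal E$ is the pullback of $\mathcal W|_{\mathcal P^\circ}$.*

*Proof.* Work étale locally at a point of $\mathcal P_\Pi$, so that the factorisation $r=r_1r_2$ persists. Let $\tilde U$ be the smooth variety obtained from $U$ by dropping the equations $F(\mathbf y(\tau))=0$ at the roots of $r_2$.

The subvariety $\Sigma_0=\{\boldsymbol\nu=0,\ \mathbf c^\xi=0\}$ of $\tilde U$ is smooth. As local equations $u_l$ for it we take the coefficients of $\mathbf c^\xi$, a suitable $k-1$ of the $\nu_i(\tau)$ at each root of $r_1$, and all the $\nu_i(\tau)$ at each root of $r_2$.

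The function $G$ lies in the ideal $(\mathbf u)$, and $G'-G$ lies in its square. So $G'=\sum u_lu_l^*$, where the restriction of $u_l^*$ to $\Sigma_0\times\mathcal E$ is independent of $\Lambda$. Let
$$\Theta=\big(\mathbf u,\ \mathbf u^*,\ (\boldsymbol\xi(\tau))_{r_2(\tau)=0}\big).$$
Both the equations of $U'$ in $\tilde U\times\mathcal E$ and the phase $G'$ are pulled back by $\Theta$ from a fixed model.

On $\Sigma_0$, neither $\Theta$ nor its smoothness for fixed $\Lambda$ depends on $\Lambda$. Let $\mathcal P^\circ$ be the union of the open sets on which these maps are smooth. Locally on $\mathcal P^\circ$, the complex $\mathcal W'$ is then constant along $\mathcal E$, and the base change map $\mathcal W'|_{\Lambda=0}\to\mathcal W$ is an isomorphism. Since $\mathcal E$ is an affine space, $\mathrm{pr}^*R\,\mathrm{pr}_*\mathcal W'\to\mathcal W'$ is an isomorphism on $\mathcal P^\circ\times\mathcal E$. This gives the asserted description of $\mathcal W'$.

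It remains to show that $\Theta$ is smooth at any point of $\mathcal P_\Pi$ as in Lemma 7.2. On $\Sigma_0$, the $u_l^*$ record three things:

- the class of $\boldsymbol\xi$ modulo $V_d^k$;
- at each root of $r_1$, the class of $\mathbf c^\nu(\tau)/r'(\tau)$ modulo the vector $(a_i\xi_i(\tau)^{k-1})_i$;
- at each root of $r_2$, the vector $\mathbf c^\nu(\tau)/r'(\tau)$.

Freeze $r_2$. The first group of functions, together with the values $\boldsymbol\xi(\tau)$ at the roots of $r_2$, transversally cuts out the locus $\boldsymbol\xi=r_2\tilde{\boldsymbol\xi}$ with $\tilde{\boldsymbol\xi}\in V_{\tilde d}^k$. On that locus we introduce $b$ as a further variable. The other two groups have independent differentials exactly when the map
$$(r_1,b,\tilde{\boldsymbol\xi},\mathbf c^\nu)\mapsto\big(c_i^\nu/r-ka_i\,b\,\tilde\xi_i^{k-1}/r_1\big)_i\in(V_{R-1}^*)^k$$
is smooth. As $c_i^\nu$ varies, $c_i^\nu/r$ fills the annihilator of $V_d$. By (7.2), it therefore suffices that
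$$(\alpha',\tilde{\boldsymbol\xi})\mapsto\big(\alpha'(\tilde\xi_i^{k-1}\,\cdot)\big)_i\in(V_d^*)^k$$
be smooth.

If it is not, there are $v_i\in V_d$, not all zero, with $\sum v_i\tilde\xi_i^{k-1}=0$ and $\alpha'(\tilde\xi_i^{k-2}v_iV_{\tilde d})=0$. Then $\alpha(\tilde\xi_i^{k-2}v_iV_{\tilde d-R_2})=0$. This contradicts Proposition 5.3(3), with $e=R_2$. ∎

### 8.2. Points away from the linear space

**Lemma 8.2.** *The set $\{\boldsymbol\nu\ne0,\ \mathbf c\ne0\}$ is negligible for $\mathcal W'$.*

*Proof.* On the support, differentiating in $\Lambda$ gives $\mathbf c^\xi=0$. Differentiating in $\mathbf c$ gives $\boldsymbol\nu\in V_d^k$ and $\boldsymbol\xi-\Lambda\boldsymbol\nu\in V_d^k$. The last condition has codimension $k(Z+1)$ in $\mathcal E$.

Fix $r$. Suppose that $\mathbf c$ vanishes at $R_0$ of its roots, so that $\mathbf c$ has at most $k(Z+1-R_0)$ parameters. The values of $\boldsymbol\xi$ at those roots add at most $kR_0$ more.

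There are at least $d+2$ other roots, and at each of them $F=\partial F/\partial\boldsymbol\xi=0$. When $\nu_i(\tau)\ne0$ this forces $\xi_i(\tau)=\nu_i(\tau)/(\zeta_i-1)$, where $\zeta_i^{k-1}=1\ne\zeta_i$. So either some $\nu_i(\tau)$ vanishes, or
$$\sum a_i(\zeta_i-1)^{1-k}\nu_i(\tau)^k=0.$$
Thus $\boldsymbol\nu(\tau)$ lies on a fixed hypersurface in $\mathbb A^k$. Moreover, $\nabla F(\mathbf y(\tau))$ is proportional to $\mathbf c(\tau)$. This leaves finitely many choices for $\boldsymbol\xi(\tau)$ if $\boldsymbol\nu(\tau)\ne0$, and at most one parameter otherwise.

Suppose that $\boldsymbol\nu$ vanishes at $R'\le d$ of these other roots. Evaluating at $d+1$ of them, including those $R'$, shows that $\boldsymbol\nu$ has at most $(k-1)(d+1-R')$ parameters. In total the dimension is at most $R+(k-1)(d+1)+\dim\mathcal E$, which suffices. ∎

At a point of the support of $\mathcal W'$ with $\boldsymbol\nu=0$ and $\boldsymbol\xi\ne0$, we have $\boldsymbol\xi\in V_d^k$, and $\mathbf c^\xi=0$ as before. Such a point lies in $\Sigma\times\mathcal E$.

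We can now repeat §7.3 on $U'$. We intersect the first and third closed sets with $\{\boldsymbol\nu=0\}$, and we replace $\mathcal D$ by $\mathcal D\cap\{\mathbf c^\xi=0\}$. Both scalings remain available, and Lemma 8.2 disposes of the new part of the support.

By Lemma 3.1, we have $T(U')=Q\,\#\mathcal E(\mathbb F_q)\,N_1'$, where
$$N_1'=q^\rho\,\#\mathcal R(\mathbb F_q)+q^{k(d+1-R)}\,\#\{(r,\boldsymbol\xi,\boldsymbol\nu)\in Y(\mathbb F_q):0\ne\boldsymbol\nu\in V_d^k\}.\tag{8.1}$$
Here we have used that $\Lambda\boldsymbol\nu$ is equidistributed when $\boldsymbol\nu\ne0$. Lemmas 3.2 and 8.1 now give
$$N_1'-N_0=Q^{-1}T^\sharp(\mathcal P_\Pi)+O_*(q^{R+D-\delta D}).\tag{8.2}$$

### 8.3. Proof of Proposition 7.1

By (7.4) and (8.2), it suffices to show that the second term of (8.1) equals $N_0+O_*(q^{2D-d/2+n})$.

For $r_0\mid r$, let $\varepsilon_{r_0}(\boldsymbol\nu)$ be the sum, over units $b$ modulo $r_0$, of the average of $\psi(\operatorname{Res}(bF(\boldsymbol\xi,\boldsymbol\nu)/r_0))$ over $\boldsymbol\xi$ modulo $r_0$. Let $\bar\varepsilon_{r_0}$ be its average over $\boldsymbol\nu$ modulo $r_0$. The difference to be estimated is
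$$q^{k(d+1)-R}\sum_r\sum_{r_0\mid r}\Big(\sum_{0\ne\boldsymbol\nu\in V_d^k}\varepsilon_{r_0}(\boldsymbol\nu)-q^{k(d+1)}\bar\varepsilon_{r_0}\Big).$$

If $\deg r_0\le d$, the bracket equals $-\varepsilon_{r_0}(0)$, which is $O(q^d)$.

Suppose that $\deg r_0>d$. Weil's bound gives $\bar\varepsilon_{r_0}\ll_*|r_0|^{1-k}$. If exactly $l$ of the $\nu_i$ are non-zero, it also gives
$$\varepsilon_{r_0}(\boldsymbol\nu)\ll_*|r_0|^{1-l/2}\prod_{\nu_i\ne0}|\gcd(\nu_i,r_0)|^{1/2}.$$
These $\boldsymbol\nu$ contribute $O_*(q^{l(d+1)}|r_0|^{1-l/2})$ to the bracket. Since $k\ge3$ and $q^d<|r_0|\le q^D$, this is $O_*(q^{D-d/2+k})$ for each $1\le l\le k$.

This proves Proposition 7.1, and with it Proposition 2.1 and Theorem 1.2. ∎

## 9. Final remarks

### 9.1. Proof of Theorem 1.1

Apply Theorem 1.2 to $F=\sum_{i\le s}(x_i^{k_i}-x_{s+i}^{k_i})$ and $f=0$. If the exponents are equal we are in case (E), with $k=s$. Otherwise we are in case (U). Since $\omega=O(1)$, for large $D$ we obtain
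$$N(0)=q^{D+2s-1}\big(1+O(q^{-1/4})\big).$$
By Cauchy–Schwarz, any set $\mathcal S$ of $s$-tuples with $\deg x_i\le D/k_i$ produces at least $(\#\mathcal S)^2/N(0)$ distinct values of $\sum x_i^{k_i}$.

Taking all $q^{D+s}$ tuples proves (2). Taking the $q^D$ monic tuples with $\deg x_i=D/k_i$ gives $\gg q^{D-2s+1}$ values. Each has degree exactly $D$, because $p>s$. Every large multiple of $L$ is allowed for $D$, so (1) follows. ∎

### 9.2. Future extensions

We have not treated equal exponents with $f\ne0$, which would give the asymptotic formula in Waring's problem for $2k$ variables. Small characteristic is a more serious obstacle. We need $p$ large in §§4–5, and $q$ large to absorb the factor $C^D$ in §2.
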